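\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\lsm}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathbf G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Blowup for defocusing NLS outside an obstacle]
{Finite time blowup for the defocusing energy-critical and cubic NLS in the exterior of a compact obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact obstacle in three dimensions, smooth except at one point, outside which the defocusing energy-critical NLS with Dirichlet boundary condition blows up in finite time. Blowup occurs for open sets of data in the domain of the Laplacian, with arbitrarily small mass and energy. The $L^\infty$ norm diverges, and so does the $H^s$ norm for a prescribed $s>1$. The same holds for the energy-subcritical cubic equation, and in a bounded domain.
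\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=\R^3\setminus\mathcal O$ be the exterior of a compact set, and let $\Delta_D$ be its Dirichlet Laplacian. We study the defocusing equation
\begin{align}\label{nls}
\begin{cases}
i\partial_tu+\Delta u=|u|^pu\equiv F(u),\qquad p\in\{2,4\},\\
u|_{\partial\Omega}=0,\\
u(0,x)=u_0(x).
\end{cases}
\end{align}
It is energy-critical for $p=4$ and subcritical for $p=2$. Whatever the obstacle, data in $D(\Delta_D)=\{f\in H^1_0(\Omega):\Delta f\in L^2\}$ generate a unique local solution, which is bounded and conserves mass and energy. We ask whether this solution must be global.

In $\R^3$ the answer for $p=4$ is yes, by Bourgain \cite{B} for radial data and by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. Li, Smith and Zhang \cite{LSZ} treated radial data outside a ball, and Killip, Visan and Zhang \cite{KVZ} treated all data outside a smooth strictly convex obstacle. Small energy solutions are global outside smooth non-trapping obstacles \cite{IP,BSS}. For $p=2$, global existence holds outside such obstacles \cite{An} and inside smooth bounded domains \cite{Pl}. All of these proofs rest on Strichartz or smoothing estimates, and hence on the geometry. In two dimensions no dispersion is needed for the cubic equation, as Brezis and Gallou\"et \cite{BG} showed. Global weak solutions exist in every domain \cite{C}. It is therefore natural to ask whether the defocusing sign and the conserved energy are enough by themselves.

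In the other direction, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} found blowup for defocusing equations in dimensions five and higher. Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} recently reached dimensions three and four. These singularities come from implosions of a compressible fluid and require a supercritical power. To our knowledge, no blowup was known for a critical or subcritical defocusing power with Dirichlet condition in a Euclidean domain.

We show that it does occur.

\begin{thm}\label{thm:main}
Let $p\in\{2,4\}$ and $1<s<\frac32$. There is a compact set $\mathcal O\subset\R^3$, whose complement $\Omega$ is connected and whose boundary is $C^\infty$ away from the origin, with the following property. For every $\delta_0>0$ there is a non-empty open subset of $D(\Delta_D)$ on which $\|u_0\|_{H^1}<\delta_0$, the maximal solution of \eqref{nls} has lifespan $T<\delta_0$, and
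\begin{align*}
\|u(t)\|_{L^\infty(\Omega)}\sim(T-t)^{-1/p},\qquad
\|(-\Delta_D)^{s/2}u(t)\|_{L^2(\Omega)}\to\infty\qquad\text{as }t\uparrow T.
\end{align*}
\end{thm}

\begin{rem}
Being open, these sets contain data in $\bigcap_kD(\Delta_D^k)$. For $p=4$ the $L^4_tL^\infty_x$ norm is infinite, so even the small data theory of \cite{BSS} fails for this obstacle. The singular point of the boundary is essential to the proof, and the case of smooth trapping obstacles remains open. The theorem asserts a loss of regularity. It does not assert that a positive amount of energy concentrates at time $T$.
\end{rem}

The obstacle is a solid body from which a sequence of shrinking cavities has been removed. The cavities communicate through small apertures. The construction has three ingredients.

$\indent\bullet$ In the $j$-th cavity, a resonance turns two quanta of frequency $q^j$ into one of frequency $q^{j+1}$ and one of frequency $q^{j-K}$. The last escapes into a long row of auxiliary cavities, which makes the conversion irreversible. The mass is halved and the volume is divided by $q^{3/2}>2$. Thus the amplitude grows and the conversion times are summable.

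$\indent\bullet$ Each conversion is an instability and needs a seed. Regular data cannot carry seeds of a fixed relative size at all scales. We take the seed from what an earlier conversion has left behind. A weak loss keeps the amplitude at the size for which the next cavity is designed.

$\indent\bullet$ At small scales the equation is weakly nonlinear. Filters between the cavities keep unwanted modes from following the cascade. A compactness argument, which looks back over the whole history of the solution, then reduces \eqref{nls} to a chain of ordinary differential equations.

The idea of a self-replicating cascade with delayed transfers is due to Tao \cite{T}, who designed the nonlinearity of an averaged Navier--Stokes equation. Here only the domain is designed. Resonant transfer through finitely many generations of NLS modes goes back to \cite{CKSTT2}. Irreversibility through loss to radiation is the mechanism of Soffer and Weinstein \cite{SW}.

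Section 2 contains the cavities and the analysis of the chain. The obstacle is assembled in Section 3, and Theorem \ref{thm:main} is proved in Section 4. Section 5 is a remark on bounded domains.

\section{Basic estimates}

\subsection{Some notation}
We write $X\lsm Y$ for $X\le CY$, and $X\sim Y$ if also $Y\lsm X$. Put $H=-\Delta_D$ and $\sigma=p/2$. Functions are extended by zero to $\R^3$. In any open set the heat kernel of $H$ is dominated by the Euclidean one. Hence the Sobolev embeddings hold for the powers of $H$, and
\begin{equation}\label{bern}
\|\one_{H\le\Lambda}f\|_\infty\lsm\Lambda^{3/4}\|f\|_2,\qquad
\|\one_{H>\Lambda}f\|_\infty\lsm\Lambda^{-1/4}\|Hf\|_2,
\end{equation}
with absolute constants.

For $K\ge3$ let $q\in(1.8,2)$ solve $q+q^{-K}=2$. We fix $K$ so large that $q^s>2$, and put $\omega_j=q^j$. Since $q>1$ is an algebraic unit, $q^j$ is irrational for $j\ne0$.

\subsection{The cells}\label{sec:cells}

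\begin{lem}[A resonant box]\label{lem:box}
There is a box $C_0$ whose lowest Dirichlet eigenvalue is $q^{-K}$, such that the following hold.
\begin{enumerate}
\item Among the numbers $q^{-K}+m(q-1)$, $m\in\Z$, $m\le6$, only $q^{-K},1,q$ are eigenvalues, and they are simple.
\item Their normalized eigenfunctions $\phi^b,\phi^a,\phi^c$ satisfy $\int(\phi^a)^2\phi^b\phi^c\psi^2>0$ for $\psi\in\{1,\phi^a,\phi^b,\phi^c\}$.
\item $k_*:=2\int(\phi^a)^{p+2}-(\sigma+1)\int(\phi^a)^p(\phi^b)^2>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take large integers $n_1,n_2$. Choose the sides so that the product of sines with indices $(l_1,l_2,l_3)$ has eigenvalue
$$
\varrho\bigl[(n_2^2-1)l_1^2+(n_1-1)^2l_2^2\bigr]+\varrho'l_3^2,\qquad
\varrho=\frac{q-1}{2n_1(n_1-1)(n_2^2-1)}.
$$
Here $\varrho'>0$ is fixed by giving $(1,1,1)$ the eigenvalue $q^{-K}$. Then $(n_1,n_2,1)$ and $(2n_1-1,1,1)$ have eigenvalues $1$ and $q$. As $\varrho'/\varrho$ is irrational, an eigenvalue of the form in (1) has $l_3=1$, $m\ge0$ and
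$$
(n_1-1)^2(l_2^2-1)=(n_2^2-1)w,\qquad w=2mn_1(n_1-1)+1-l_1^2\ge0.
$$
An integer quadratic polynomial with non-zero discriminant is a square only on a set of density zero. So for fixed $n_1$ and most $n_2$, we must have $w=0$ or $w=(n_1-1)^2$. That is,
$$
l_1^2=2mn_1(n_1-1)+1\qquad\text{or}\qquad l_1^2=(2m-1)n_1^2-2(m-1)n_1.
$$
For most $n_1$, this forces $m\in\{0,2\}$ in the first case and $m=1$ in the second. This proves (1).

In (2), the factors from the second and third variables are positive. For the first variable put $l=2n_1-1$. The functions $\sin x\sin lx$, $\sin^3x\sin lx$ and $\sin x\sin^3lx$ have no constant term and no $\cos4n_1x$ term. Their $\cos2n_1x$ coefficients are negative, as are those of $\sin^2n_1x$ and $\sin^4n_1x$. Finally, $|C_0|^\sigma k_*$ equals $15/4$ for $p=2$ and $115/8$ for $p=4$.
\end{proof}

Identify $\{x_3=0\}$ with $\mathbb C$. Stand $C_0$ on this plane, so that at the point $\ell>0$ of its base the inward normal derivatives of $\phi^a,\phi^b,\phi^c$ are positive. Put $C_j=q^{-j/2}C_0$ for $j\in\Z$. We take $\ell$ large, so that these boxes are far apart compared with their size.

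Let $w=-\frac12\log q$, and let $\mathcal T$ be the open triangle with vertices $-w$, $0$, $Kw+2\pi i$. It is half of a fundamental parallelogram of $\Z w+2\pi i\Z$. Thus $\exp$ is injective on $\mathcal T$, and the sets $q^{-j/2}\ell\exp\mathcal T$ are disjoint. Choose a smooth simply connected domain $P\Subset\ell\exp\mathcal T$ that contains a disc of radius $10$ and meets the bases of $C_{-1}$, $C_0$ and $C_K$. The \emph{filters} are
$$
\Phi_0=P\times(-\ell',0),\qquad\Phi_j=q^{-j/2}\Phi_0,
$$
with $\ell'$ chosen so that the ground state $\phi^f$ of $\Phi_0$ has eigenvalue $1$.

The Dirichlet eigenvalues $\lambda_k(P)$ of a generic smooth domain are linearly independent over $\mathbb Q$ \cite{PS}. We perturb $P$ so that this holds. The eigenvalues of $\Phi_0$ are
$$
l^2\bigl(1-\lambda_1(P)\bigr)+\lambda_k(P),\qquad k,l\ge1.
$$
Unless $k=l=1$, this is a non-constant affine function of $\lambda_1(P)$ as $P$ is dilated. After a slight dilation, therefore,
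\begin{equation}\label{filter}
\text{no higher eigenvalue of a filter lies in }\bigcup_j\bigl(\operatorname{spec}C_j\cup q^j\mathbb Q\bigr).
\end{equation}

\subsection{The damped chain}
For small $\tau>0$ put $\tau'=\sqrt{1-2\tau^2}$ and
\begin{multline*}
(\sigma+1)\,h(b,a,c)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_{C_0}
\bigl|e^{i\vartheta}b\phi^b+\tau'a\phi^a+e^{-i\vartheta}\tau c\phi^c\bigr|^{p+2}dx\,d\vartheta\\
+\int_{\Phi_0}|\tau a\phi^f|^{p+2}dx.
\end{multline*}
Then $h$ is a polynomial in $|a|^2,|b|^2,|c|^2$ plus $2g\Re(\bar a^2bc)$, where $g=O(\tau)$. By Lemma \ref{lem:box}, $g$ is a positive constant if $p=2$, and a positive combination of $|a|^2,|b|^2,|c|^2$ if $p=4$. Thus
$$
h_{\bar b}=k^bb+ga^2\bar c,\qquad h_{\bar a}=k^aa+2g\bar abc,\qquad h_{\bar c}=k^cc+ga^2\bar b,
$$
with $k^a,k^b,k^c$ real and homogeneous of degree $p$.

Let $\mu<\frac12$ satisfy $q^s\mu>1$, and put $R=(\mu q^{3/2})^\sigma$. Note that
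$$
q\mu<1<q^{3/2}\mu,\qquad q^2\mu>1.2,\qquad 1<R<q.
$$
Write $c_j=\sqrt\mu\,a_{j+1}$, and let an index $j$ on $h,g,k$ denote evaluation at $(b_j,a_j,c_j)$. The chain is
\begin{equation}\label{chain}
\begin{aligned}
ib_j'&=R^j\bigl[(3-i)b_j+h_{\bar b,j}-\eps e^{i\theta R^jt}a_{j-K}\bigr],\\
ia_j'&=R^j\bigl[h_{\bar a,j}-i\beta a_j-\eps(R\mu)^Ke^{-i\theta R^{j+K}t}b_{j+K}\bigr]
+R^{j-1}\mu^{-1/2}h_{\bar c,j-1}.
\end{aligned}
\end{equation}
We use the quantities
$$
A_j=|a_j|^2,\qquad B_j=|b_j|^2,\qquad\cN_j=A_j+2B_j,\qquad Q_j=\mu A_j-B_{j-1}.
$$

We first consider a single transfer: $\eps=\beta=0$, and only $b_0,a_0,a_1$ are non-zero. Then $A=A_0+2|c_0|^2$ is conserved. The ratio $y=\bar a_0^2b_0/(A_0\bar c_0)$ satisfies
\begin{equation}\label{riccati}
\begin{aligned}
y'&=-\bigl(1+i(3+k^b+k^c-2k^a)\bigr)y-igA_0(1+y^2)+O(|c_0|^2),\\
(\log|c_0|)'&=-gA_0\Im y+O(|c_0|^2),
\end{aligned}
\end{equation}
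with the coefficients evaluated at $(0,a_0,0)$. Define $A_*$ by $k_*A_*^\sigma=4$. If $A_0\le2A_*$ and $\tau$ is small, the main part of the first equation contracts the disc $|y|\le\frac12$ exponentially to a point $y_*(A_0)=O(\tau)$. The resulting growth rate of $|c_0|$ is
$$
\gamma(A)=-gA\Im y_*(A)=\frac{C\tau^2A^{2\sigma}}{1+(3-k_*A^\sigma)^2}+O(\tau^4),\qquad C>0,
$$
where the error is estimated in $C^1$. For the main term, $d\log\gamma/d\log A=-2\sigma$ at $A_*$. So for small $\tau$, the function $\gamma$ is positive and $\gamma'<0$ near $A_*$. We take $\mu$ so close to $\frac12$ that $A^*=A_*/(2\mu)<\frac32A_*$ and $\gamma'<0$ on $[A_*,A^*]$.

\begin{lem}[One transfer]\label{lem:transfer}
For $A$ near $A_*$ there is a solution with $c_0\neq0$ such that $c_0\to0$ and $|y|\le\frac12$ as $t\to-\infty$. It is unique up to time translation and constant phases, and depends continuously on $A$. As $t\to+\infty$, we have $(b_0,a_0)\to0$ and $A_1\to A/(2\mu)$.
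\end{lem}

\begin{proof}
For fixed $A$, the pair $(y,|c_0|^2)$ solves a smooth autonomous system. The point $(y_*(A),0)$ is hyperbolic with a one-dimensional unstable manifold, which gives the first assertions. Next, $\cN_0'=-4B_0$ and $Q_1'=2B_0$. Thus $b_0\in L^2_t$, and $|c_0|$ is bounded below for $t\ge0$. All derivatives are bounded, so $b_0$ and $b_0'$ tend to zero. The equation for $b_0$ then gives $a_0\to0$.
\end{proof}

Along this solution, the next pair $\xi=(b_1,\bar c_1)$ obeys, after linearization and with a source of unit size,
\begin{equation}\label{seed}
\xi'=R\begin{pmatrix}-1-i(3+k^b)&-iga_1^2\\ ig\bar a_1^2&ik^c\end{pmatrix}\xi
+iRe^{i\theta Rt}\begin{pmatrix}1\\0\end{pmatrix}.
\end{equation}
The coefficients are evaluated at $(0,a_1(t),0)$. Since $a_1$ decays exponentially at $-\infty$, exactly one solution is bounded there and has $\xi_2(-\infty)=0$.

\begin{lem}[Seeding]\label{lem:seed}
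There is $\theta\in\R$ such that, for all $A$ near $A_*$, this solution satisfies $|\xi_2|\to\infty$ and $|\xi_1|\le\frac14|\xi_2|$ as $t\to+\infty$.
\end{lem}

\begin{proof}
Take $A=A_*$. After multiplying $\xi_1$ by $\bar a_1^2/A_1$, the matrix converges as $t\to+\infty$. The eigenvalues of the limit have real parts $R\gamma(A^*)$ and $-R(1+\gamma(A^*))$. So the system has an exponential dichotomy on $[0,\infty)$, and the adjoint system has a non-zero row solution $\psi$ that decays exponentially at $+\infty$.

At $-\infty$, the component $\psi_2$ is bounded and $\psi_1$ decays exponentially. Also $\psi_1\not\equiv0$, because $ga_1^2\ne0$. Therefore
$$
\lim_{t\to+\infty}\psi\xi=iR\int_\R\psi_1(t)e^{i\theta Rt}\,dt,
$$
and this is non-zero for some $\theta$. For that $\theta$, the solution $\xi$ grows exponentially and aligns with the unstable direction, where $|\xi_1/\xi_2|=O(\tau)$.

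At a fixed late time, $\cN_0$ is small, $|\xi_2|$ is large and $|\xi_1|<\frac14|\xi_2|$. These conditions are open in $A$. They imply the conclusion, since the monotonicity of $\cN_0$ keeps the matrix near its limit.
\end{proof}

Let $\Gamma'(A)=\gamma(A)/A$. Define $\beta_0$ and $A_\circ$ by
$$
2\beta_0=\Gamma(A^*)-\Gamma(A_*),\qquad\Gamma(A_\circ)=\Gamma(A_*)+\beta_0.
$$
Consider the map $X\mapsto X^+$ given by
\begin{equation}\label{return}
\Gamma(A)=\Gamma(X)-\beta_0,\qquad\Gamma(X^+)=\Gamma\bigl(A/(2\mu)\bigr)-\beta_0.
\end{equation}
It fixes $A_\circ$, with derivative $\gamma(A^*)/\gamma(A_*)\in(0,1)$. Fix a closed interval $\mathcal W$ around $A_\circ$ that is mapped into its own interior. We take it so small that Lemmas \ref{lem:transfer} and \ref{lem:seed} apply to the corresponding values of $A$. Finally set
$$
L=\log\frac1\eps,\qquad\beta=\frac{\beta_0}L,\qquad\eta=L^{-1/3},\qquad\Theta=L^{5/4},\qquad d=\lceil L^2\rceil.
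$$

The state at the \emph{start of stage $i$} is described by
\begin{align}
&A_i\in\mathcal W,\qquad\tfrac12\sqrt\eps\le|a_{i+1}|\le2\sqrt\eps,\qquad|b_i|\le\tfrac12|c_i|,\tag{S1}\\
&|b_{i+j}|\le L\eps\quad(1\le j\le K+1),\tag{S2}\\
&\cN_{i-j}\le\eta^2(2-R^{-j/2})\ \ (1\le j\le d),\quad Q_{i-j}\ge e^{-jL^{2/3}}\ \ (1\le j<K),\tag{S3}\\
&|a_{i+2}|\le\eps^{5/4},\qquad|b_{i+K+2}|\le L\eps.\tag{S4}
\end{align}
The bounds \emph{during stage $i$} are
\begin{align}
&A_j,B_j\le2A_*\quad(i-d\le j\le i+K+2),\qquad A_i+A_{i+1}\ge\tfrac12A_*,\tag{B1}\\
&|a_{i+2}|\le\sqrt\eps,\tag{B2}\\
&|a_{i+j}|\le\eps\quad(3\le j\le K+3).\tag{B3}
\end{align}

\begin{prop}\label{prop:chain}
Let $\eps$ be small, and let $(a_j,b_j)$ solve \eqref{chain} on $[0,t^*]$, where $t^*\le\Theta$. With $i=0$, assume {\rm(S1)--(S4)} at $t=0$ and {\rm(B1)--(B3)} on $[0,t^*]$. Assume also that $|a_j|+|b_j|\le L^2$ for $j<-d$.

Then $t^*<\Theta$, {\rm(B1)} is strict, and $|b_2|\lsm L\eps$. If moreover $|a_2(t^*)|=\sqrt\eps$, then $t^*>1$, and {\rm(S1)--(S3)} hold strictly at $t^*$ with $i=1$.
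\end{prop}

\begin{proof}
We argue along an arbitrary sequence of solutions with $\eps\to0$, and pass to subsequences freely. If $t^*$ falls inside one of Steps 3--5, the estimates are used only up to $t^*$. Put $\Pi_j=2g_j\Im(a_j^2\bar b_j\bar c_j)$. For $-d\le j\le2$,
\begin{equation}\label{flux}
\begin{aligned}
A_j'&=-2R^j(\Pi_j+\beta A_j)+\mu^{-1}R^{j-1}\Pi_{j-1}+O(\eps L^2R^j),\\
B_j'&=R^j(\Pi_j-2B_j)+O(\eps L^2R^j).
\end{aligned}
\end{equation}
The equation for $b_j$ also gives
\begin{equation}\label{bahead}
|b_1|\lsm\sqrt\eps,\qquad|b_j|\le L\eps e^{-t}+C\eps\quad(2\le j\le K+2).
\end{equation}

\emph{Step 1: upper bounds behind the front.}
By \eqref{flux},
$$
\cN_j'+4R^jB_j\le CR^j\bigl(|\Pi_{j-1}|+\eps L^2\bigr).
$$
Suppose that $\cN_j\le3\eta^2$ and $R^j\int B_j\le\eta^2$ for $-d\le j\le-1$. For $-d<j\le-1$, Cauchy--Schwarz gives
$$
R^j\int|\Pi_{j-1}|\lsm\eta^4(\Theta R^j)^{1/2}=o(\eta^2)R^{j/2}.
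$$
For $j=-d$ the left side is at most $L^CR^{-d}=o(\eta^2)$. By continuity the supposition holds throughout. Hence $\cN_j\le\cN_j(0)+o(\eta^2)R^{j/2}$ for $-d<j\le-1$, which is the bound required at stage $1$. In the same way $\int|\Pi_{-1}|\lsm\eta^3\Theta^{1/2}=o(1)$. So $\cN_0$ is non-increasing up to $o(1)$, and $\int B_0\lsm1$.

\emph{Step 2: lower bounds behind the front.}
Let $1-K\le j\le0$. We have $|\Pi_j|\le C\tau A_j|b_j|$ with $C$ independent of $\tau$, and $\mu A_j=Q_j+B_{j-1}$. For small $\tau$, the term $2R^{j-1}B_{j-1}$ in $Q_j'$ absorbs the other multiples of $B_{j-1}$. As long as $Q_j\ge0$, this leaves
$$
Q_j'\ge-C(|b_j|+\beta)Q_j-C\eps L^2.
$$
Since $\int(|b_j|+\beta)\lsm L^{5/8}$ and $Q_0(0)\sim1$, we get $Q_j>e^{-(|j|+1)L^{2/3}}$, as required. In particular $|b_{-K}|\le|a_{1-K}|$. As $K\ge3$, all neighbors of $a_{1-K}$ are $O(\eta)$. So \eqref{chain} gives
\begin{equation}\label{source}
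|a_{1-K}|=\eps^{o(1)},\qquad|a_{1-K}'|=o(1)\,|a_{1-K}|.
\end{equation}

\emph{Step 3: growth of $a_1$.}
Fix a small $\rho>0$, and let $t_f$ be the first time at which $|c_0|=\rho$. Before $t_f$, equations \eqref{riccati} hold with additional errors $o(1)$, as long as $|y|\le\frac12$ and $|c_0|\ge\eps^{3/4}$. Moreover, by \eqref{flux} and Step 1,
$$
A_0'=O(|c_0|^2)+o(1),\qquad A_0(t)=A_0(0)e^{-2\beta t}+O(|c_0|^2)+o(1).
$$
The contraction in \eqref{riccati} and a continuity argument give $|y|\le\frac12$ and
$$
(\log|c_0|)'=\gamma(A_0)+O(e^{-t/2}+|c_0|^2)+o(1).
$$
In particular $|c_0(t)|\lsm e^{-c(t_f-t)}$. Integrating from $|c_0(0)|\sim\sqrt\eps$, we find
$$
\int_0^{t_f}\gamma\bigl(A_0(0)e^{-2\beta t}\bigr)\,dt=\tfrac12L+o(L).
$$
Thus $t_f\sim L$. The translates of $(b_0,a_0,a_1)$ by $t_f$ converge locally uniformly to the solution of Lemma \ref{lem:transfer}. Its parameter $A$ is given by \eqref{return} with $X=\lim A_0(0)$.

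\emph{Step 4: the next seed.}
Put $\xi=(b_1,\bar c_1)/(\eps e^{i\theta Rt_f}a_{1-K}(t_f))$. By \eqref{source}, the source in the equation for $\xi_1$ is $O(e^{o(1)|t-t_f|})$. After translation by $t_f$, it converges locally to the source in \eqref{seed}. By \eqref{bahead}, the equation for $\xi_2$ has a source of size $\eps^{1-o(1)}$. The remaining nonlinear terms change the matrix by $O(\eps)$.

Initially $|\xi_1|\le\eps^{-o(1)}$ and $|\xi_2|\le\eps^{1/4-o(1)}$. On $[0,t_f/2]$ we have $A_1\le\eps^c$, and the damping multiplies the initial value of $\xi_1$ by at most $\eps^c$. Hence at $t_f/2$ we have $\xi_2=o(1)$ and $|\xi_1|\lsm e^{o(1)t_f}$. On $[t_f/2,t_f]$ we have $A_1\lsm e^{-c(t_f-t)}$. Duhamel's formula and dominated convergence now show that $\xi(t_f+\cdot)$ converges locally uniformly to the solution in Lemma \ref{lem:seed}. Up to any bounded time after $t_f$, we have $|a_2|\le\eps^{1-o(1)}$.

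\emph{Step 5: growth of $a_2$.}
Take $t_g=t_f+T_0$ with $T_0$ large. After $t_g$, Step 1 shows that $\cN_0$ stays as small as we wish. At $t_g$ we have $|b_1|\le\frac12|c_1|$ and $|c_1|=\eps^{1+o(1)}$. The source $\eps a_{1-K}$ is then an arbitrarily small multiple of $|c_1|$, and by \eqref{source} it remains so while $c_1$ grows exponentially.

We can therefore repeat Step 3 for $(b_1,a_1,c_1)$, with errors that vanish as $\eps\to0$ and then $T_0\to\infty$. It follows that $t^*\lsm L$. If $|a_2(t^*)|=\sqrt\eps$, then $t^*-t_g\sim L$, $|b_1|<\frac12|c_1|$ at $t^*$, and $A_1(t^*)\to X^+$, which lies in the interior of $\mathcal W$. Steps 1, 3 and 5 also show that (B1) is strict, and \eqref{bahead} gives (S2).

\emph{Step 6: decay of $a_0$.}
It remains to show that $\cN_0(t^*)=o(\eta^2)$. On $[t_g,t^*]$ we have $|c_0|\sim1$, so
$$
\frac d{dt}\Im(a_0^2\bar b_0\bar c_0)\ge cA_0^2-C\bigl(A_0|b_0|+|a_0|\eta^2|b_{-1}|+\eps\bigr).
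$$
Let $Y=\cN_0-c'\Im(a_0^2\bar b_0\bar c_0)$ with $c'>0$ small. Then $Y\sim\cN_0$, and Young's inequality gives
$$
Y'\le-cY^2+C(\eta^2|b_{-1}|)^{4/3}+C\eps L^2.
$$
Hence $Y(t^*)\lsm L^{-1}+\eta^4\Theta^{1/3}=o(\eta^2)$.
\end{proof}

\section{Construction of the obstacle}

\subsection{Towers and couplings}
Let $N\ge2$. A \emph{tower of frequency $\omega$} is a vertical stack of $N$ boxes, each with eigenvalues
$$
\omega\bigl[\tfrac12(1-N^{-2})(l_1^2+l_2^2)+N^{-2}l_3^2\bigr].
$$
Each box has lowest eigenvalue $\omega$, width $\sim\omega^{-1/2}$ and volume $\sim N\omega^{-3/2}$. We stand a tower of frequency $\omega_{j-K}$ on top of $C_j$, and hang one of frequency $\omega_j$ below $\Phi_j$.

All these boxes and filters are called \emph{cells}. They are disjoint, and the configuration is invariant under dilation by $q^{1/2}$. A \emph{cluster} is $C_j$ or $\Phi_j$ together with its tower, and its cells have \emph{generation} $j$. Let $H_0$ be the direct sum of the Dirichlet operators $-\Delta$ of the cells. Its separated real eigenfunctions, chosen orthonormal and compatibly with the dilation, are called \emph{modes}.

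\emph{Class $j$} consists of the following modes of eigenvalue $\omega_j$:
$$
\phi^c\text{ in }C_{j-1},\qquad\phi^f\text{ in }\Phi_j,\qquad\phi^a\text{ in }C_j,\qquad\phi^b\text{ in }C_{j+K},
$$
together with the ground states in the towers of $\Phi_j$ and $C_{j+K}$. Denote the coordinates by $(c,f,a,b)$, $(f^l)_{l\le N}$ and $(b^l)_{l\le N}$. The first four form the \emph{core}. A mode that belongs to a class is \emph{active}.

Let $S$ be the matrix of the form $|c-f|^2/\tau^2+|f/\tau-a/\tau'|^2$. On the coordinates $(c,f,a)$ its kernel is spanned by $(\tau,\tau,\tau')$, and it has two positive eigenvalues $\varsigma_1,\varsigma_2$. Since $\mu$ may be chosen in an interval after $\tau$ is fixed, we may assume that
\begin{equation}\label{generic}
R\notin\mathbb Q(\varsigma_1,\varsigma_2).
\end{equation}
Put $\theta_0=\theta/(2-R-R^{-K})$, which is defined because $1<R<q$, and put $\eps'=\eps\tau^{-1}R^K\mu^{K/2}$. For $J,\kappa>0$, let $\G$ be the real symmetric matrix of the form
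\begin{multline*}
\kappa\langle S\cdot,\cdot\rangle+\theta_0(|c|^2+|f|^2+|a|^2)+R^K\bigl(3+(2-R)\theta_0\bigr)|b|^2\\
-2\Re\Bigl[\eps'f\bar b+\tau^{-1}\sqrt{\beta J}\,f\overline{f^1}+\sqrt{R^KJ}\,b\overline{b^1}
+J\sum_{l<N}\bigl(f^l\overline{f^{l+1}}+b^l\overline{b^{l+1}}\bigr)\Bigr].
\end{multline*}

\begin{lem}[The towers act as damping]\label{lem:damp}
Let $\mathsf P$ be the projection on the core. There is a sequence of triples $(J,N,\kappa)$, with $N,\kappa\to\infty$, along which $e^{i\kappa tS}\mathsf Pe^{-it\G}\mathsf P$ converges locally uniformly on $t\ge0$. The limit is a semigroup commuting with $S$. On vectors $(\tau z,\tau z,\tau'z,b)$ it is the flow of
$$
iz'=(\theta_0-i\beta)z-\eps'\tau b,\qquad ib'=R^K\bigl(3+(2-R)\theta_0-i\bigr)b-\eps'\tau z.
$$
\end{lem}

\begin{proof}
First let $\kappa\to\infty$. By averaging, $\G-\kappa S$ is replaced by its block diagonal part with respect to the eigenspaces of $S$. On $\ker S$, solve for the tower coordinates with zero initial data. This adds the terms
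$$
-\beta\int_0^tJm_N(J(t-t'))z(t')\,dt',\qquad-R^K\int_0^tJm_N(J(t-t'))b(t')\,dt'
$$
to $z'$ and $b'$ respectively. Here $m_N(t)$ is the $(1,1)$ entry of $e^{it\mathsf A}$, and $\mathsf A$ is the adjacency matrix of a path with $N$ vertices. As $N\to\infty$, it converges locally uniformly to
$$
m(t)=\frac2\pi\int_0^\pi e^{2it\cos\vartheta}\sin^2\vartheta\,d\vartheta.
$$
We have $|m(t)|\lsm(1+t)^{-3/2}$ and $\int_0^\infty m=1$. So as $J\to\infty$ the functions $z,b$ are uniformly Lipschitz, and the two terms converge to $-\beta z$ and $-R^Kb$. Now take a diagonal sequence.
\end{proof}

\subsection{The apertures}
Fix $(J,N,\kappa)$. Each non-zero off-diagonal entry $\G_{\phi\phi'}$ in class $j$ is negative, and the cells of $\phi$ and $\phi'$ share a flat piece of wall. Choose there, compatibly with the dilation, a point where the inward normal derivatives $\nu(\phi)$ and $\nu(\phi')$ are positive. At this point we open a disc whose radius $\delta$ is given by
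$$
\tfrac23\delta^3\nu(\phi)\nu(\phi')=-R^j\G_{\phi\phi'}.
$$
Thus $\delta\sim\omega_j^{-1/2}(R/q)^{j/3}$. Cells joined by a disc are \emph{adjacent}.

Next we alter the three sides of each $C_j$ and the heights of the other cells, keeping adjacent cells in contact. We do this so that each active mode $\phi$ of class $j$ acquires the eigenvalue
$$
\omega_j+R^j\G_{\phi\phi}+\tfrac23\sum\delta^3\nu(\phi)^2,
$$
where the sum runs over all apertures of its cell. This is possible in $C_j$ because the squared index vectors of $\phi^b,\phi^a,\phi^c$ are linearly independent. The relative alterations are asymptotic to constant multiples of $(R/q)^j$.

Let $\Omega^\sharp$ be the union of the altered cells of all sufficiently large generations, the open discs between them, the exterior of a large ball, and a vertical tunnel from the first upper tower to that exterior. This set is open and connected.

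\begin{lem}[Quasimodes]\label{lem:quasi}
Let $\phi$ be a mode with eigenvalue $\lambda$, and put $\hbar=(R/q)^n$. There are functions $\phi_n\in H^1_0(\omega_n^{1/2}\Omega^\sharp)$ and $G_n$, supported in a fixed ball, such that $\phi_n\to\phi$ in $L^2$, $G_n\to G_\phi$ in $L^1$, $\hbar\|G_n\|_2\to0$, and
\begin{equation}\label{quasi}
\int\bigl(\nabla w\cdot\nabla\phi_n-\lambda w\phi_n\bigr)=\hbar\int wG_n,\qquad w\in H^1_0(\omega_n^{1/2}\Omega^\sharp).
\end{equation}
The function $G_\phi$ is supported in the cell of $\phi$ and the adjacent cells. On modes with a common eigenvalue, the matrix $\int G_\phi\phi'$ is real and symmetric. On class $j$ it equals $R^j\G$.
\end{lem}

\begin{proof}
This is the classical calculation for a small aperture \cite{Ra}. Let $\tilde\phi$ be the eigenfunction of the altered and dilated cell that corresponds to $\phi$. Its eigenvalue is $\tilde\lambda=\lambda+\hbar(s_\phi+o(1))$ for some $s_\phi\in\R$. Green's formula gives
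$$
\int(\nabla w\cdot\nabla\tilde\phi-\tilde\lambda w\tilde\phi)=-\sum_D\int_D\nu w,
$$
where $\nu$ is the inward normal derivative and $D$ runs over the apertures of the cell.

Consider one aperture $D=\{x_3=0,\ |x|<\delta\}$. Here $\delta^3/\hbar$ is a constant. Let $\Psi$ be the Poisson extension to both half-spaces of $\pi^{-1}(1-|x|^2)_+^{1/2}$. In the unit disc of $\R^2$ one has $(-\Delta)^{1/2}(1-|x|^2)_+^{1/2}=\pi/2$. Hence $-\Delta[\delta\Psi(x/\delta)]$ is the surface measure of $D$ in the domain $\{x_3\ne0\}\cup D$. Moreover $0\le\Psi\lsm|x|^{-2}$, and
$$
\delta^{-2}\Psi(x/\delta)\to\Psi_\infty(x):=\frac23\cdot\frac{|x_3|}{2\pi|x|^3}.
$$
Let $\psi$ be the finite energy Dirichlet solution in that domain with source $\nu$ on $D$. By the maximum principle, $\psi=(\nu(0)+O(\delta))\,\delta\Psi(x/\delta)$.

Put $\phi_n=\tilde\phi+\sum_D\zeta\psi$, where $\zeta$ is a fixed smooth cutoff equal to $1$ near the center of $D$. The surface terms cancel, and \eqref{quasi} holds with
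$$
\hbar G_n=(\tilde\lambda-\lambda)\tilde\phi-\sum_D\bigl([\Delta,\zeta]\psi+\lambda\zeta\psi\bigr).
$$
The stated convergences follow by dominated convergence, and by reflection for $\nabla\psi$ on the support of $\nabla\zeta$. Finally, $\Psi_\infty$ is $\frac23$ times the Poisson kernel. So for a mode $\phi'$ of eigenvalue $\lambda$, Green's formula gives
$$
\int G_\phi\phi'=s_\phi\langle\phi,\phi'\rangle-\frac2{3\hbar}\sum_D\delta^3\nu(\phi)\nu(\phi').
$$
On class $j$ this is $R^j\G$, by construction.
\end{proof}

We write $\G_0$ for the matrix $\int G_\phi\phi'$, set equal to zero between different eigenvalues. Lemma \ref{lem:box}(1), \eqref{filter} and the irrationality of $q^K$ and $q^{K+1}$ give the following.
\begin{equation}\label{block}
\begin{gathered}
\text{$\G_0$ does not couple active modes to inactive ones,}\\
\text{and it couples inactive modes only within a cluster.}
\end{gathered}
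\end{equation}

We now smooth the boundary. For the first $j$ modes of each cell of generation $j$, approximate the corrected eigenfunction to within $e^{-j^2}$ in $H^1$. We use a function in $C_c^\infty(\Omega^\sharp)$ supported near that cell. The supports form a locally finite family in $\R^3\setminus\{0\}$. Join them to each other and to a neighborhood of infinity by a locally finite family of arcs in $\Omega^\sharp$. Take a smooth function on $\R^3\setminus\{0\}$, supported in $\Omega^\sharp$, that is at least $1$ on all these sets.

\emph{We define $\Omega$ to be the unbounded component of the set where this function exceeds a fixed regular value in $(0,1)$.} Its complement is compact, and its boundary is smooth away from the origin.

From now on $\phi_n$ denotes the approximating function. Then \eqref{quasi} holds in $\omega_n^{1/2}\Omega$, with an additional error $o(\hbar)\|w\|_{H^1}$. If $H$ denotes the operator of the dilated domain, we obtain
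\begin{equation}\label{calculus}
\chi(H)\phi_n\to\chi(\lambda)\phi\quad\text{in }L^1\cap L^2,\qquad\chi\in C_c^\infty(\R).
\end{equation}
Indeed, $(H+1)^{-1/2}(H-\lambda)\phi_n\to0$ in $L^2$, so the spectral measure of $\phi_n$ concentrates at $\lambda$. Finite speed of propagation for $\cos t\sqrt H$ bounds $(1+|x|^2)\chi(H)\phi_n$ in $L^2$, which gives the convergence in $L^1$.

\section{Proof of Theorem \ref{thm:main}}

\begin{defn}[Solution]
A \emph{solution} on an interval $I$ is a function $u\in C(I;D(H))\cap C^1(I;L^2)$ such that $iu_t=Hu+F(u)$.
\end{defn}

\begin{thm}[Local well-posedness]\label{thm:local}
Each $u_0\in D(H)$ generates a unique maximal solution. It conserves mass and energy, and it continues as long as $\|Hu\|_2$ stays bounded. The function $u_t$ solves the linearized equation in Duhamel form.
\end{thm}

This is Kato's argument \cite{K}. On a short interval, the Duhamel map is an $L^\infty_tL^2_x$ contraction on a set of functions with $u(0)=u_0$ that is bounded in $L_t^\infty D(H)\cap W_t^{1,\infty}L^2$. One estimates $u_t$ by differentiating in time and using \eqref{bern}, and recovers $Hu$ from the equation.

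\medskip
\textbf{Convention.} The parameters are chosen in the order $K$, $\tau$, $\mu$, $\theta$, $\mathcal W$, $\eps$, $(J,N,\kappa)$. The generation $j_0$ at which the solution starts is chosen last. Implicit constants and the exponent in $L^C$ are independent of $\eps$ and of $(J,N,\kappa)$. The amplitude and the size of $\|Hu\|_2^2$ at stage $j$ will be measured by
$$
\alpha_j=(\mu^j\omega_j^{3/2})^{1/2}=R^{j/p},\qquad Z_j=\mu^j\omega_j^2.
$$

Given a solution $u$, consider the coefficients $e^{i\omega_jt}\langle u(t),\phi\rangle$ of the modes of class $j$. Let $M_j$ be the sum of their squared moduli. Let $\mu^{j/2}a_j$ be their component along $(\tau,\tau,\tau')$, and let $\mu^{(j+K)/2}b_{j+K}$ be their coordinate $b$. Put $\cE_j=\|\one_{H>\omega_j}u\|_2^2$.

We add one condition at the start $t_i$ of stage $i$, and one during that stage:
\begin{align}
&\|Hu\|_2^2-\sum_{j=i-d}^{i+1}\omega_j^2M_j\le\eps^3Z_i,\tag{S5}\\
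&t-t_i\le\Theta R^{-i},\qquad\|Hu\|_2^2\le L^2Z_i,\qquad\cE_j\le L^2\mu^j\quad(i-d<j<i).\tag{B4}
\end{align}
For $j\ge i$, the last inequality follows from the second. We refer to (S1)--(S5) as $(\mathrm S_i)$, and to (B1)--(B4) as $(\mathrm B_i)$.

Let $v_0$ be the combination of the vectors $(\tau,\tau,\tau')$ in the various classes for which
$$
a_{j_0}=\sqrt{A_\circ},\qquad a_{j_0+1}=\sqrt\eps,\qquad a_j=L^{-1}\quad(j_0-K<j<j_0),
$$
and all other $a_j$ vanish. Define
$$
\mathcal U(j_0,\delta)=\bigl\{u_0\in D(H):\ \mu^{-j_0}\|u_0-v_0\|_2^2+Z_{j_0}^{-1}\|Hu_0-H_0v_0\|_2^2<\delta\bigr\}.
$$
This set is open. By \eqref{calculus}, it is non-empty once $j_0$ is large in terms of $\delta$. For small $\delta$, its elements satisfy $(\mathrm S_{j_0})$ and $(\mathrm B_{j_0})$, as well as $\|u_0\|_2^2\lsm\mu^{j_0}$ and $\|u_0\|_{H^1}^2\lsm(q\mu)^{j_0}$.

We say that $u$ \emph{reaches stage $n$} if there are times $0=t_{j_0}<\dots<t_n$ with the following properties. Condition $(\mathrm S_i)$ holds at $t_i$ for $i\le n$. Condition $(\mathrm B_i)$ holds on $I_i=[t_i,t_{i+1}]$ for $i<n$, and $(\mathrm B_n)$ holds at $t_n$. In that case we let $I_n=[t_n,t^*]$ be the largest interval on which $(\mathrm B_n)$ holds. By Theorem \ref{thm:local}, the solution exists beyond $t^*$. So at $t^*$, one of the inequalities in $(\mathrm B_n)$ is an equality.

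Theorem \ref{thm:main} will follow from the next statement.

\begin{thm}\label{thm:step}
For small $\eps$, there are $(J,N,\kappa)$, $\delta>0$ and $j_*$ with the following property. Suppose that $j_0\ge j_*$, $u_0\in\mathcal U(j_0,\delta)$, and $u$ reaches stage $n$. Then $|I_n|\ge R^{-n}$, and $u$ reaches stage $n+1$ with $t_{n+1}=t^*$.
\end{thm}

We first control the frequencies far below the front.

\begin{lem}\label{lem:low}
Let $j_0$ be large and $\delta$ small, and let $u$ reach stage $n$. Then $\cE_j\le L^3\mu^j$ on $[0,t^*]$ for all $j\in\Z$. In particular $\|u\|_\infty\lsm L^{3/2}\alpha_i$ on $I_i$.
\end{lem}

\begin{proof}
The second assertion follows from the first by \eqref{bern} and (B4). The first holds for $j\le j_0$ by conservation of mass, and on $I_i$ for $j>i-d$ by (B4). By continuity, it suffices to assume it on some interval $[0,t]$ and to improve it for $j>j_0$ and $t\ge t_{j+d}$.

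Write $u=u_<+u_>$ with $u_>=\one_{H>\omega_j}u$. Summing over frequencies, we have on $I_i$, $i\ge j$,
$$
\frac{\|u_<\|_\infty}{\alpha_j}+\frac{\|Hu_<\|_2}{Z_j^{1/2}}+\frac{\|u_>\|_2}{\mu^{j/2}}
+\frac{\|u_>\|_6}{(q\mu)^{j/2}}+\frac{\|u_>\|_\infty}{\alpha_i}\lsm L^{3/2}.
$$
Since $\alpha_j^{-2}(q\mu)^{3j/2}=\mu^{j/2}$, it follows that
\begin{align*}
\int_{t_{j+d}}^t\|F(u)-F(u_<)\|_2
&\le L^C\sum_{i\ge j+d}R^{-i}\bigl(R^j\mu^{j/2}+\alpha_i^{p-2}(q\mu)^{3j/2}\bigr)\\
&\le L^C\alpha_d^{-2}\mu^{j/2}.
\end{align*}
Conservation of energy gives $\|F(u_<)\|_2\le L^C\alpha_j^{p-2}$, which is $o(\omega_j\mu^{j/2})$ as $j\to\infty$. Also
$$
\|\partial_tF(u_<)\|_2\le L^CR^j\bigl(Z_j^{1/2}+\|F(u)\|_2\bigr).
$$
In Duhamel's formula for $u_>$, integrate the term containing $F(u_<)$ by parts in time. This gains a factor $\omega_j^{-1}$. We obtain
$$
\|u_>(t)\|_2\le\|u_>(t_{j+d})\|_2+\bigl(L^C\alpha_d^{-2}+o(1)\bigr)\mu^{j/2}\le(L+1)\mu^{j/2},
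$$
where we used (B4) on $I_{j+d-1}$.
\end{proof}

Now fix $(J,N,\kappa)$. Consider a sequence of solutions with $j_0\to\infty$ and $\delta\to0$, each reaching some stage $n\ge j_0$. Replace each $u$ by
$$
\alpha_n^{-1}u\bigl(t_n+R^{-n}t,\ \omega_n^{-1/2}x\bigr),
$$
and subtract $n$ from the indices of all classes and stages. The last stage is then stage $0$, and
$$
iu_t=\hbar^{-1}Hu+F(u),\qquad\hbar=(R/q)^n\to0.
$$
After passing to a subsequence, $t^*$ and all the $t_i$ converge. The number of stages is either constant (a \emph{finite history}) or tends to infinity (an \emph{infinite history}).

\begin{lem}[Averaging]\label{lem:average}
Along a subsequence, $e^{i\lambda t/\hbar}\langle u(t),\phi\rangle$ converges uniformly on each stage, for every mode $\phi$ with eigenvalue $\lambda$. The limits are the coefficients of a solution $v$ of
\begin{equation}\label{network}
iv'=\G_0v+\mathcal F(v),\qquad
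\mathcal F(v)=\lim_{\vartheta_0\to\infty}\frac1{\vartheta_0}\int_0^{\vartheta_0}e^{i\vartheta H_0}F(e^{-i\vartheta H_0}v)\,d\vartheta.
\end{equation}
All inactive coefficients of $v$ vanish.
\end{lem}

\begin{proof}
On each stage $\|u\|_\infty$ and $\|Hu\|_2$ are bounded, so $u$ is bounded in $H^1_{\rm loc}(\R^3)$. Let $\chi\in C_c^\infty(0,\infty)$ equal $1$ at $\lambda$, and vanish at the other eigenvalues of the cell of $\phi$ and of the adjacent cells. Put $w=\chi(H)u$. This function is bounded in $H^1\cap L^\infty$.

By \eqref{calculus}, $\langle w,\phi'\rangle=\chi(\lambda')\langle u,\phi'\rangle+o(1)$ for every mode $\phi'$ with eigenvalue $\lambda'$. So by Rellich's theorem, on those cells $w$ differs by $o(1)$ in $L^2$ from $\sum_{\lambda'=\lambda}\langle u,\phi'\rangle\phi'$. Now \eqref{quasi} and \eqref{calculus} give
$$
\Bigl(i\frac d{dt}-\frac\lambda\hbar\Bigr)\langle w,\phi_n\rangle
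=\sum_{\lambda'=\lambda}(\G_0)_{\phi\phi'}\langle u,\phi'\rangle+\langle F(u),\phi\rangle+o(1).
$$
The Arzel\`a--Ascoli theorem yields the limit $v$, and $\|H_0v\|_2^2\le L^2Z_i$ on $I_i$. By Rellich's theorem again,
\begin{equation}\label{local}
u-e^{-itH_0/\hbar}v\to0\quad\text{in }L^\infty_tL^2_{\rm loc}.
\end{equation}
On each cell, $e^{-i\vartheta H_0}v$ is a uniform limit of trigonometric polynomials in $\vartheta$. We may therefore average the nonlinear term, and \eqref{network} follows.

Let $v^{\rm act}$ be the active part of $v$. In $C_0$, the time frequencies of $F(e^{-i\vartheta H_0}v^{\rm act})$ are among the numbers listed in Lemma \ref{lem:box}(1). The other $C_j$ are dilates of $C_0$. In any other cell there is only one frequency, the lowest eigenvalue. Thus $\mathcal F(v^{\rm act})$ is active.

Let $e(t)$ be the squared $L^2$ norm of $v-v^{\rm act}$ on one cluster. By \eqref{block} and the symmetry of $\G_0$,
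$$
|e'|\le C\|H_0v\|_2^p\,e,
$$
with $C$ depending on the cluster. The coefficient is integrable over the whole history, because
\begin{equation}\label{past}
\sum_{i\le0}R^{-i}Z_i^\sigma=\sum_{i\le0}q^{\sigma i/2}<\infty.
\end{equation}
If the history is finite, then $e$ vanishes initially. If it is infinite, then $e(t_i)\to0$ as $i\to-\infty$. In both cases $e\equiv0$.
\end{proof}

From now on $M_j$, $a_j$ and $b_j$ refer to $v$. Let $(\mathsf b_j,\mathsf a_j,\mathsf c_j)$ be the three active coefficients of $v$ in $C_j$. Since $\G_0$ preserves each class, \eqref{network} gives
\begin{equation}\label{masslaw}
M_j'=\Pi^\sharp_{j-1}-2\Pi^\sharp_j+\Pi^\sharp_{j+K},\qquad
|\Pi_j^\sharp|\lsm\omega_j^{3p/4}|(\mathsf b_j,\mathsf a_j,\mathsf c_j)|^{p-2}|\mathsf a_j^2\mathsf b_j\mathsf c_j|.
\end{equation}
Lemma \ref{lem:low} gives $M_j\lsm L^3\mu^j$ for all $j$.

The next lemma shows that no part of $Hu$ escapes to high frequencies or to spatial infinity.

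\begin{lem}[Strong convergence]\label{lem:strong}
If $\eps$ is small, then $Hu-H_0e^{-itH_0/\hbar}v\to0$ in $L^2$, uniformly on each stage.
\end{lem}

\begin{proof}
Let $z=i\hbar u_t=Hu+\hbar F(u)$. In the original variables, conservation of energy gives $\|F(u)\|_2\le L^C\alpha_n^{p-2}=o(Z_n^{1/2})$. Hence $z=Hu+o(1)$ in $L^2$. With $F_{\bar u}(u)=\sigma|u|^{p-2}u^2$, the linearized equation gives
\begin{equation}\label{zlaw}
\frac d{dt}\|z\|_2^2=-2\Im\int F_{\bar u}(u)\bar z^2.
\end{equation}
Similarly, put $V=e^{-i\vartheta H_0}v$. Integrating by parts in $\vartheta$ in \eqref{network}, we get
\begin{equation}\label{vlaw}
\frac d{dt}\|H_0v\|_2^2=-2\operatorname*{mean}_\vartheta\ \Im\int F_{\bar u}(V)\overline{H_0V}^{\,2}.
\end{equation}
So along a subsequence, $\|Hu\|_2^2-\|H_0v\|_2^2$ converges uniformly to a Lipschitz function $\cD\ge0$. By \eqref{calculus}, it suffices to show that $\cD=0$. We claim that on $I_0$, for some $c>0$,
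\begin{equation}\label{defect}
|\cD'|\le L^C\cD^{1+c}.
\end{equation}

Let $v_k$ and $V_k$ be the parts of $v$ and $V$ in the classes $|j|\le k$. Then $V_k\to V$ in $L^\infty$. Let $U$ be $e^{-itH_0/\hbar}v_k$ with each $\phi$ replaced by $\chi(H)\phi_n$, where $\chi$ is supported near the eigenvalue of $\phi$ and equals $1$ there. Put $r=u-U$. By \eqref{calculus},
$$
\|Hr\|_2^2\to\cD+\|H_0(v-v_k)\|_2^2.
$$
By \eqref{bern} and Lemma \ref{lem:low},
$$
\|r\|_\infty\lsm\sum_j\min\bigl(L^{3/2}\alpha_j,\ \omega_j^{-1/4}\|Hr\|_2\bigr)\le L^C\|Hr\|_2^{2c}.
$$
Replacing $F_{\bar u}(u)$ by $F_{\bar u}(U)$ in \eqref{zlaw} causes an error of at most
$$
L^C\int|r|\bigl(|Hr|^2+|HU|^2\bigr)+o(1).
$$
Let $\hbar\to0$ and then $k\to\infty$. The first term contributes at most $L^C\cD^{1+c}$, and the second vanishes by \eqref{local}.

We next remove the high frequencies of $z$. Take $\Lambda\notin\operatorname{spec}H_0$, and put $z_<=\one_{H\le\Lambda}z$ and $z^\pm=z\pm z_<$. The quantity
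$$
Y(t)=\int_0^\infty\!\!\int F_{\bar u}(U)\,\overline{e^{-\rho H}z^-}\;\overline{e^{-\rho H}z^+}\,dx\,d\rho
$$
is $O(\Lambda^{-1})$. We have $i\partial_tz^\pm=\hbar^{-1}Hz^\pm+O_{L^2}(1)$ and $\hbar\|U_t\|_\infty=O_k(1)$. Therefore
$$
\hbar Y'=i\int F_{\bar u}(U)\,(\bar z^2-\bar z_<^2)+O_k(\Lambda^{-1}).
$$
So in any time integral we may replace $z$ by $z_<$, at a cost $O_k(\Lambda^{-1})$.

The function $z_<$ is bounded in $H^1\cap L^\infty$, and it differs from $\one_{H_0\le\Lambda}H_0e^{-itH_0/\hbar}v$ by $o(1)$ in $L^2_{\rm loc}$. Also $F_{\bar u}(U)$ is bounded, and it is tight in $L^1$. We can therefore average in time as $\hbar\to0$. Letting $\Lambda\to\infty$ and then $k\to\infty$, we recover the right side of \eqref{vlaw}. This proves \eqref{defect}.

By scaling, the same inequality holds for $\cD/Z_i$ on $I_i$, in the time variable $R^it$. Condition (S5) gives $\cD(t_i)\le\eps^3Z_i$. So for small $\eps$, the function $\cD$ grows by a factor at most $1.1$ on each stage. If the history is finite, then $\cD$ vanishes initially. If it is infinite, then $\cD\le1.1^{|i|+1}\eps^3Z_i$ after time $t_i$. This tends to zero as $i\to-\infty$, because $q^2\mu>1.2$.
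\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Suppose that the assertion fails for every triple of Lemma \ref{lem:damp}. For each triple, take a sequence of counterexamples with $j_0\to\infty$ and $\delta\to0$. Lemmas \ref{lem:average} and \ref{lem:strong} give a limit $v$. We now let $(J,N,\kappa)$ run through its sequence. Passing to subsequences, we may assume that the stage times converge, and that the same inequality of $(\mathrm B_0)$ is an equality at $t^*$ in all the counterexamples.

\emph{Step 1: the limit solves the chain.}
Write Duhamel's formula for class $j$ in \eqref{network}, starting from the beginning of the history. The initial term either vanishes or is a multiple of $(\tau,\tau,\tau')$. By \eqref{past}, the integral converges uniformly in the triple. The nonlinear terms in the towers have $\ell^2$ norm at most $C_jN^{-\sigma}M_j^{(p+1)/2}$, because of the volume of their cells. So they disappear in the limit.

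Expand the core of class $j$ in eigenvectors of $S$, and remove the oscillation $e^{-i\kappa R^jtS}$. By Lemma \ref{lem:damp}, the resulting coefficients are equicontinuous, so we may assume that they converge. In the nonlinear terms, only monomials whose frequencies of order $\kappa$ cancel survive.

Consider the components of class $j$ outside $\ker S$. In each cell, the only other frequencies of order $\kappa$ come from one of the classes $j\pm1$. So by \eqref{generic}, every surviving monomial in the equations for these components contains one of them as a factor. They vanish, by Gronwall's inequality and \eqref{past}.

On the kernels of $S$, the averaged potential energy is
$$
\sum_jq^{3\sigma j/2}h\bigl(\mu^{j/2}b_j,\ \mu^{j/2}a_j,\ \mu^{j/2}c_j\bigr),
$$
and the linear terms are given by Lemma \ref{lem:damp}. Multiply $a_j$ by $e^{i\theta_0R^jt}$ and $b_j$ by $e^{i\theta_0(2-R)R^jt}$. This leaves $h$ invariant, and the resulting functions solve \eqref{chain}. They satisfy all the hypotheses of Proposition \ref{prop:chain}.

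In the next two steps, the triple is far out in its sequence.

\emph{Step 2: ahead of the front.}
Let $W=\sum_{j\ge3}\omega_j^2M_j$. Then $W(0)\le\eps^3$ by (S5). On $I_0$ we have $\omega_j^{3/4}M_j^{1/2}\le L^C$ for all $j$, and $\omega_j^{3/4}M_j^{1/2}\lsm W^{1/2}$ for $j\ge3$. So \eqref{masslaw} gives
$$
|W'|\le L^C\bigl(|\mathsf a_2|^2|\mathsf b_2|\,W^{1/2}+W^{3/2}\bigr).
$$
By (B2) and Proposition \ref{prop:chain}, $|\mathsf a_2|^2|\mathsf b_2|\lsm L\eps^2$. Hence
\begin{equation}\label{ahead}
W\le1.1\,\eps^3\qquad\text{on }I_0.
\end{equation}
In particular (B3) is strict. At $t^*$, conditions (S4), (B2) and (B3) hold strictly with $i=1$.

\emph{Step 3: behind the front.}
Let $-d<j\le2$. We have $M_j\lsm\mu^j$ at $t_{j-2}$ by (S5), or at the initial time if the history starts later. From then on, \eqref{masslaw}, (B1), (B3) and Step 1 give $|M_j'|\lsm R^j\mu^j$. The remaining time is $O(\Theta R^{-j})$, so $M_j\lsm\Theta\mu^j$. Moreover
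\begin{equation}\label{behind}
\sum_{j\le-d}\omega_j^2M_j\lsm L^3Z_{-d}\le\eps^4.
\end{equation}
Lemma \ref{lem:strong} now gives, in the limit,
$$
\|Hu\|_2^2\lsm\Theta,\qquad\cE_j\le\sum_{k\ge j}M_k\lsm\Theta\mu^j\quad(-d<j<0).
$$
Since $\Theta\ll L^2$, and $t^*<\Theta$ by Proposition \ref{prop:chain}, condition (B4) is strict.

\emph{Step 4: conclusion.}
Proposition \ref{prop:chain} shows that (B1) is also strict. The equality at $t^*$ must therefore be $|a_2(t^*)|=\sqrt\eps$. The proposition then gives $t^*>1$, and (S1)--(S3) strictly for $i=1$. By \eqref{ahead}, \eqref{behind} and Lemma \ref{lem:strong}, the left side of (S5) for $i=1$ is in the limit at most
$$
1.1\,\eps^3+C\eps^4<\eps^3Z_1.
$$
Finally, (B1) for $i=1$ follows from (B1) for $i=0$, (S1) and \eqref{ahead}.

These are finitely many strict inequalities. They therefore hold for the counterexamples themselves, far enough along the sequences. Also, (B4) for $i=1$ at $t^*$ follows from (B4) for $i=0$. So these solutions do reach the next stage, which is a contradiction.
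\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the obstacle given by Theorem \ref{thm:step}, and let $u_0\in\mathcal U(j_0,\delta)$ with $j_0$ large. Constants may now depend on $\eps$. By induction, $u$ reaches every stage, and $|I_n|\sim R^{-n}$. Thus $T=\lim t_n\sim R^{-j_0}$, and $T-t\sim R^{-n}$ on $I_n$.

By (B1), at each time of $I_n$ some mode of class $n$ or $n+1$ has a coefficient of size $\gtrsim\mu^{n/2}$. H\"older's inequality gives
$$
\|u(t)\|_{L^r}\gtrsim\mu^{n/2}\,\omega_n^{\frac32(\frac12-\frac1r)},\qquad2\le r\le\infty.
$$
With Lemma \ref{lem:low}, this shows that $\|u(t)\|_\infty\sim\alpha_n\sim(T-t)^{-1/p}$. In particular $T$ is the lifespan. By Sobolev embedding,
$$
\|H^{s/2}u(t)\|_2^2\gtrsim(q^s\mu)^n\to\infty.
$$
Finally, both $T$ and $\|u_0\|_{H^1}$ tend to zero as $j_0\to\infty$.
\end{proof}

\section{The case of a bounded domain}

The unbounded part of $\Omega$ played no role. After rescaling it recedes to infinity, and it was controlled only through estimates that are valid in every open set. If we omit the tunnel and the exterior of the ball from $\Omega^\sharp$, and take for $\Omega$ the component containing the chosen supports, the same proof gives the following.

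\begin{thm}
The conclusion of Theorem \ref{thm:main} also holds in a bounded connected open set $\Omega\subset\R^3$ whose boundary is $C^\infty$ away from one point.
\end{thm}

\end{document}
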